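\documentclass[reqno]{amsart}
\usepackage{amssymb,amsmath,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathcal F}
\newcommand{\hl}{|\partial|}
\DeclareMathOperator{\sn}{sn}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\arcosh}{arcosh}
\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}

\title[Global minimality of the kink crystal]{Global minimality of the kink crystal for the\\ 1D Gross--Neveu and Larkin--Ovchinnikov problems}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We study the mean-field free energy of one-dimensional Dirac fermions coupled to a periodic field, at arbitrary temperature and chemical potential. First, we prove that among all complex-valued fields of all periods the minimizer is unique up to symmetries, real up to a phase, and either constant or a rescaled snoidal function. Second, we give necessary and sufficient conditions for each case. This establishes the phase diagram predicted for the large-$N$ Gross--Neveu model and for one-dimensional superconductors in a Zeeman field. Third, we identify the minimizer when the fermions have a bare mass. The proofs use a nonlinear Fourier transform, an obstacle problem for the half-Laplacian, and a rank argument for Loewner matrices.
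\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

We consider the Dirac operator
\[
H_u=\begin{pmatrix}-i\partial_x&u\\ \bar u&i\partial_x\end{pmatrix}
\]
on the line, where the field $u:\R\to\C$ belongs to
\[
\mathcal P=\bigcup_{L>0}\{u\in H^1_{\mathrm{loc}}(\R):\ u(\cdot+L)=u\}.
\]
The period is not prescribed. We write $\langle\cdot\rangle$ for the mean over a period and $N_u$ for the integrated density of states of $H_u$. Given a temperature $T>0$ and a chemical potential $\mu\geq0$, set
\[
g(E)=\sum_\pm T\log\Big(2\cosh\frac{E\pm\mu}{2T}\Big).
\]
For $T=0$, set $g(E)=\max(|E|,\mu)$. The \emph{free energy} per unit length is
\begin{equation}\label{eq:F}
\F(u)=\lim_{\Lambda\to\infty}\Big(\frac{\log 2\Lambda}{2\pi}\langle|u|^2\rangle-\frac12\int_{-\Lambda}^{\Lambda}\big(g-g(\Lambda)\big)\,(dN_u-dN_0)\Big).
\end{equation}
The coupling constant has been absorbed in the unit of energy. The functional $\F$ is invariant under
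\begin{itemize}
\item translations, $u\mapsto u(\cdot-x_0)$,
\item changes of phase, $u\mapsto e^{i\theta}u$.
\end{itemize}

For real $u$, $\F$ is the grand potential of the Gross--Neveu model \cite{GN} in the limit of many flavors, and of the continuum Peierls model of doped polyacetylene \cite{TLM}. For complex $u$, it is the quasiclassical BCS free energy of a one-dimensional superconductor, and $\mu$ is the Zeeman field.

Three kinds of ground states have been proposed. Constant fields lead to the phase diagram of Wolff \cite{Wo}. Fulde and Ferrell \cite{FF} suggested plane waves. Larkin and Ovchinnikov \cite{LO} suggested real periodic fields, which in one dimension take the form of the \emph{kink crystal}
\begin{equation}\label{eq:sn}
u_{a,b}(x)=(b-a)\sn\Big((a+b)x,\frac{b-a}{b+a}\Big),\qquad 0<a<b.
\end{equation}

These fields were found to solve the Euler--Lagrange equation in \cite{BGK} at $T=0$, and in \cite{MF,MN} at $T>0$. They underlie the revised Gross--Neveu phase diagram of Thies and Urlichs \cite{TU,STU1}; see also \cite{BDT}. At positive temperature this diagram rests on comparisons within a family of exact solutions, supported by stability analysis \cite{KPRSW} and by numerics \cite{dFW}. To our knowledge, it has remained open whether some other field has a lower free energy.

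More is known in neighboring situations. At zero temperature, Belokolos \cite{Be} and Brazovskii, Dzyaloshinskii and Krichever \cite{BDK} used finite-gap theory to find the ground states of closely related Peierls models. There the gaps are tied to a sharp Fermi level, a mechanism which is absent for $T>0$. For the discrete Peierls chain at half filling, the minimizers were determined in \cite{KL} at $T=0$ and in \cite{GKS} at $T>0$.

We solve the minimization problem for all values of the parameters. Our first result identifies the minimizer.

\begin{theorem}\label{thm:1}
For every $T\geq0$ and $\mu\geq0$, the functional $\F$ has a minimizer on $\mathcal P$, unique up to translation and change of phase. It is $0$, or a positive constant, or a kink crystal $u_{a,b}$.
\end{theorem}

In particular the real and complex problems have the same minimum, and a non-constant plane wave is never a ground state.

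Our second result decides between the three cases. Let $\nu=g''/2$, which is an even probability measure, and define
\begin{equation}\label{eq:V}
V(E)=\int\log\big(2|E-s|\big)\,d\nu(s),\qquad
\mathcal K(b)=\int_0^bV(E)\arcosh\frac bE\,dE .
\end{equation}

\begin{theorem}\label{thm:2}
The minimizer of Theorem~\ref{thm:1} is
\begin{itemize}
\item[(i)] zero if and only if $V\geq0$ on $\R$;
\item[(ii)] a non-zero constant if and only if $\mathcal K(b)\leq0$ for some $b>0$;
\item[(iii)] a kink crystal in all other cases.
\end{itemize}
At $T=0$ it is a non-zero constant for $\mu\leq2/\pi$ and a kink crystal for $\mu>2/\pi$. For each $\mu>2/\pi$, it is a kink crystal for all sufficiently small $T$.
\end{theorem}

Our third result concerns fermions with a bare mass. In suitable units the functional becomes
\[
\F_c(u)=\F(u)-\frac c\pi\langle u\rangle,\qquad u\in\mathcal P\text{ real},\quad c>0.
\]
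We confirm the form of the ground state proposed by Schnetz, Thies and Urlichs \cite{STU2}. Given $m,\alpha>0$ and $k\in(0,1)$, let
\begin{equation}\label{eq:W}
W(x)=m^2+\alpha^2k^2\big(2\sn^2(\alpha x,k)-1\big).
\end{equation}
Let $y>0$ be the Floquet solution of $y''=Wy$ which grows at $+\infty$. We call $y'/y$ a \emph{kink--antikink crystal}.

\begin{theorem}\label{thm:3}
For every $T\geq0$, $\mu\geq0$ and $c>0$, the functional $\F_c$ has a minimizer among real $u\in\mathcal P$, unique up to translation. It is a positive constant or a kink--antikink crystal.
\end{theorem}

One symmetry of our problem resembles an idea of Gustafson, Le Coz and Tsai \cite[Lemma~3.5]{GLT}. To show that a minimizer for the cubic Schr\"odinger energy is real, and then an elliptic function, they replace the Fourier coefficients $u_j$ by $\big((|u_j|^2+|u_{-j}|^2)/2\big)^{1/2}$. (The same symmetrization appears in Fourier restriction theory \cite{CS}.) The functional $\F$ is not polynomial in $u$, and we work with a nonlinear Fourier transform, the Lyapunov exponent $\gamma_u(E)$ of $H_u$. For a small $L$-periodic field, $\gamma_u$ has a bump of area close to $\frac\pi2|u_j|^2$ near $E=\pi j/L$. The analogue of their rearrangement is thus
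\[
\gamma_u^\sharp(E)=\tfrac12\big(\gamma_u(E)+\gamma_u(-E)\big),
\]
and it preserves $\F$.

Unlike in \cite{GLT}, the rearranged object need not come from a field. It does satisfy two linear inequalities obeyed by every Lyapunov exponent, and $\F$ is linear in it. We therefore solve the resulting linear program by duality. The dual is an obstacle problem, whose positivity set is the union of the spectral gaps of the minimizer. The main difficulty is to count the components of this set when $T>0$. We do so by comparing two Loewner matrices \cite{Lo}, one positive definite and one which has rank at most two after a Schur product.

Spectral data were already used as variables for the Gross--Neveu model in \cite{DHN}. Obstacle problems in the spectral variable go back to Lax and Levermore \cite{LL}, and our identity \eqref{eq:sum} is a sum rule in the spirit of \cite{KS}.

Section~\ref{sec:prel} collects facts on Dirac operators and on the half-Laplacian. Section~\ref{sec:dual} introduces the rearrangement and solves the dual problem. Theorems~\ref{thm:1} and~\ref{thm:3} are proved in Section~\ref{sec:var}, and Theorem~\ref{thm:2} in Section~\ref{sec:phase}.

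\section{Preliminaries}\label{sec:prel}

\subsection{The Half-Laplacian}

We write $\hl=(-\partial_E^2)^{1/2}$, so that
\[
\hl f(E)=\frac1\pi\,\mathrm{p.v.}\int\frac{f(E)-f(s)}{(E-s)^2}\,ds.
\]
Its fundamental solution is $-\frac1\pi\log|E|$. Its Green function on $(-R,R)$ is
\[
\Gamma_R(E,s)=\frac1\pi\log\frac{R^2-Es+\sqrt{(R^2-E^2)(R^2-s^2)}}{R|E-s|},
\]
extended by zero \cite{BGR}. This kernel is positive on $(-R,R)^2$ and defines a positive definite operator on $L^2(-R,R)$. For $f\in L^2(-R,R)$, the function $\Gamma_Rf$ is continuous on $\R$, vanishes outside $(-R,R)$, and satisfies $\hl\Gamma_Rf=f$ in $(-R,R)$.

\begin{lemma}[maximum principle]\label{lem:mp}
Let $f:\R\to(-\infty,+\infty]$ be continuous, integrable and compactly supported. If $\hl f\geq0$ on $\{f<0\}$ in the sense of distributions, then $f\geq0$.
\end{lemma}

\begin{proof}
Extend $f$ to both half-planes by its Poisson integral. The extension is lower semicontinuous, tends to $0$ at infinity, and is superharmonic outside $\{E\in\R:f(E)\geq0\}$. Hence it has no negative minimum.
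\end{proof}

\subsection{Periodic Dirac Operators}

Let $u\in\mathcal P$ have period $L$. The equation $H_uy=zy$ reads
\[
y'=Ay,\qquad A=i\begin{pmatrix}z&-u\\ \bar u&-z\end{pmatrix}.
\]
Let $M(x,z)$ be the transfer matrix from $x$ to $x+L$, let $D(z)=\frac12\operatorname{tr}M$, and let $\sigma_3=\operatorname{diag}(1,-1)$. The \emph{gap set} of $u$ is $\mathcal G(u)=\R\setminus\sigma(H_u)$. We use the following standard facts \cite{GK,KK,Ko}.

\begin{itemize}
\item[(F1)] $M$ is entire in $z$, it lies in $SU(1,1)$ for real $z$, and $\partial_xM=[A,M]$. As $|z|\to\infty$, $M=e^{izL\sigma_3}+o(e^{L|\im z|})$.
\item[(F2)] $\sigma(H_u)=\{E\in\R:|D(E)|\leq1\}$, and this set has no isolated point. The zeros of $1-D^2$ are real. The endpoints of the components of $\mathcal G(u)$ are simple zeros. All other zeros are double, and $M=\pm I$ at these points.
\item[(F3)] The Lyapunov exponent $\gamma_u=L^{-1}\arcosh\max(|D|,1)$ is bounded and continuous on $\R$, and positive exactly on $\mathcal G(u)$. Moreover,
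\[
\int\gamma_u\,dE=\frac\pi2\langle|u|^2\rangle,\qquad\int E^2\gamma_u\,dE<\infty.
\]
\item[(F4)] The measure $dN_u$ has support $\sigma(H_u)$ and a density in $L^p_{\mathrm{loc}}$ for all $p<2$. The quasimomentum $z+\frac1\pi\int\frac{\gamma_u(s)}{s-z}ds$ has boundary values $\pi N_u+i\gamma_u$ from the upper half-plane.
\end{itemize}

By (F4) and the Cauchy--Riemann equations, $\hl\gamma_u=1-\pi N_u'$. By mollification, it follows that
\begin{equation}\label{eq:dual}
\int\gamma_u\,\hl f=\int f\,dE-\pi\int f\,dN_u
\end{equation}
whenever $f\in L^4$ has compact support and $\hl f$ is a finite measure.

If $u$ is real, the matrices $A(x,0)$ commute with each other and $D(0)=\cosh(L\langle u\rangle)$. Therefore
\begin{equation}\label{eq:mean}
\gamma_u(0)=|\langle u\rangle|\qquad\text{for real }u.
\end{equation}

\subsection{Classification of Fields with Few Gaps}

The next lemma belongs to classical finite-gap theory \cite{GH}. We include a proof because the period is not fixed in advance.

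\begin{lemma}\label{lem:class}
Let $u\in\mathcal P$, $0<a<b$ and $0<m<a$.
\begin{itemize}
\item[(a)] $\mathcal G(u)=\emptyset$ if and only if $u=0$.
\item[(b)] $\mathcal G(u)=(-b,b)$ if and only if $u=be^{i\theta}$ for some $\theta\in\R$.
\item[(c)] $\mathcal G(u)=(-b,-a)\cup(a,b)$ if and only if $u=e^{i\theta}u_{a,b}(\cdot-x_0)$ for some $\theta,x_0\in\R$.
\item[(d)] Up to translation, there is exactly one real $u\in\mathcal P$ with $\langle u\rangle\geq0$ and $\mathcal G(u)=(-b,-a)\cup(-m,m)\cup(a,b)$. It is the kink--antikink crystal with $\alpha^2=b^2-m^2$ and $\alpha^2k^2=b^2-a^2$.
\end{itemize}
\end{lemma}

\begin{proof}
Suppose that $\mathcal G(u)$ has $n<\infty$ components. Let $Q$ be the monic polynomial of degree $2n$ vanishing at their endpoints. By (F2), $1-D^2=Qs^2$, where $s$ is entire and real on $\R$, and
\[
P=\frac{M-DI}{is}
\]
is entire in $z$. On the circles $|z|=\pi(j+\frac12)/L$, (F1) gives $P=\pm z^n(\sigma_3+o(1))$. Hence $P$ is a polynomial in $z$, with leading term $z^n\sigma_3$ for a suitable choice of the sign of $s$. It satisfies $P^2=QI$ and $\partial_xP=[A,P]$. Since $M\in SU(1,1)$ for real $z$, we can write for such $z$
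\[
P=\begin{pmatrix}p&-\beta\\ \bar\beta&-p\end{pmatrix},
\]
with $p$ real and monic of degree $n$, and $\deg\beta\leq n-1$. The two identities become
\begin{equation}\label{eq:lax}
p^2-|\beta|^2=Q,\qquad\partial_x\beta=2i(z\beta-up),\qquad\partial_xp=i(\bar u\beta-u\bar\beta).
\end{equation}
The coefficient of $z^n$ in the second equation shows that $u$ is the coefficient of $z^{n-1}$ in $\beta$. The coefficients of $p$ and $\beta$ thus solve a closed polynomial system of ODEs, and $u$ is smooth.

If $n=0$, we get $u=0$. If $Q=z^2-b^2$, we get $p=z$, $|u|=b$ and $u'=0$. If $Q=(z^2-a^2)(z^2-b^2)$, comparing coefficients gives
\[
p=z^2+\tfrac12(|u|^2-a^2-b^2),\qquad\beta=uz+\frac{u'}{2i},
\]
together with
\begin{gather*}
u''=2(|u|^2-a^2-b^2)u,\qquad\im(\bar uu')=0,\\
|u'|^2=\big((b-a)^2-|u|^2\big)\big((a+b)^2-|u|^2\big).
\end{gather*}
After a change of phase, $u$ and $u'$ are real at one point, so $u$ is real everywhere by uniqueness for the ODE. The case $|u|\geq a+b$ is impossible, since a periodic function cannot satisfy $uu''>0$. Hence $|u|\leq b-a$, and $u$ is a translate of $u_{a,b}$.

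Conversely, for each of these fields the formulas above define a periodic solution $P$ of \eqref{eq:lax}, which therefore commutes with $M$. At a real point where $Q\neq0$ we deduce $M=DI+isP$ with $s$ real, so that $1-D^2=Qs^2$. By (F2), $\mathcal G(u)=\{Q<0\}$. This proves (a), (b) and (c).

For real $u$, the spectrum of $H_u$ is symmetric, and $H_u^2$ is unitarily equivalent to the direct sum of the isospectral operators $-\partial_x^2+u^2\pm u'$. The gap set is thus the one in (d) if and only if $-\partial_x^2+u^2+u'$ has spectrum $[m^2,a^2]\cup[b^2,\infty)$. By Hochstadt's theorem \cite{Ho}, the smooth real periodic potentials with this spectrum are exactly the translates of the Lam\'e potential \eqref{eq:W}, with the stated $\alpha$ and $k$.

The real periodic solutions of $u'+u^2=W$ are the logarithmic derivatives of the positive Floquet solutions of $y''=Wy$. As $0$ lies below the spectrum, there are exactly two of them. One has positive mean and the other has negative mean. This proves (d).
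\end{proof}

\section{Rearrangement and Duality}\label{sec:dual}

In this section $c\geq0$, and $\F_0=\F$. Fields are assumed to be real when $c>0$.

\subsection{The Free Energy in Spectral Variables}

The function $V$ in \eqref{eq:V} is even, belongs to $L^2_{\mathrm{loc}}$, is locally bounded above, and behaves like $\log|E|$ at infinity.

\begin{lemma}\label{lem:F}
For $u\in\mathcal P$, the limit \eqref{eq:F} exists and
\[
\pi^2\F(u)=\int V\gamma_u\,dE=\int V\gamma_u^\sharp\,dE.
\]
\end{lemma}

\begin{proof}
Let $\Lambda>\mu$ and $g_\Lambda=(g-g(\Lambda))\mathbf 1_{(-\Lambda,\Lambda)}$. We have
\[
g_\Lambda''=2\nu\mathbf 1_{(-\Lambda,\Lambda)}-g'(\Lambda)(\delta_\Lambda+\delta_{-\Lambda}),\qquad
\hl g_\Lambda=\frac1\pi\log|\cdot|*g_\Lambda''.
\]
Apply \eqref{eq:dual} to $g_\Lambda$, and use (F3) and $dN_0=dE/\pi$. The expression under the limit in \eqref{eq:F} equals
\begin{multline*}
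\frac1{\pi^2}\int\gamma_u(E)\Big(\log2+\int_{-\Lambda}^\Lambda\log|E-s|\,d\nu(s)\\
+(1-g'(\Lambda))\log\Lambda-\frac{g'(\Lambda)}2\log\Big|1-\frac{E^2}{\Lambda^2}\Big|\Big)dE.
\end{multline*}
The tails of $\nu$, and hence $1-g'(\Lambda)$, are exponentially small. The last term contributes $O(\Lambda^{-2})$ on $|E|\leq\Lambda/2$, because $\int E^2\gamma_u<\infty$. It contributes $O(\Lambda^{-1/2})$ on $|E|>\Lambda/2$, by the Cauchy--Schwarz inequality and $\int E^2\gamma_u^2<\infty$. This gives the first equality. The second holds because $V$ is even.
\end{proof}

Both $\gamma_u$ and its rearrangement $\gamma_u^\sharp$ satisfy the linear constraints
\begin{equation}\label{eq:cone}
\gamma\geq0,\qquad\hl\gamma\leq1.
\end{equation}
We are led to minimize $\int V\gamma-\pi c\gamma(0)$ among even functions satisfying \eqref{eq:cone}.

\subsection{The Dual Problem}

We now construct even Lagrange multipliers $\psi$ and $\phi$ for the two constraints.

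\begin{proposition}\label{prop:dual}
There exist even functions $\phi,\psi\geq0$ such that
\begin{equation}\label{eq:obs}
\hl\phi+V-\pi c\,\delta_0=\psi\ \text{ on }\R,\qquad\psi=0\ \text{ a.e. on }G:=\{\phi>0\}.
\end{equation}
The function $\psi$ is locally bounded. The function $\phi$ is compactly supported and continuous on $\R\setminus\{0\}$, and $\phi+c\log|E|$ extends continuously to $0$.
\end{proposition}

When $c>0$ we set $\phi(0)=+\infty$, so that $0\in G$.

\begin{proof}
\emph{Step 1: a barrier.} Write $V=V_+-V_-$ and note that $V_-$ has compact support. Let
\[
q=-\tfrac1\pi\log|\cdot|*(V_-+\pi c\,\delta_0).
\]
Take $\eta\in C_c^\infty(\R;[0,1])$ equal to $1$ near $\{0\}\cup\supp V_-$. Choose $C_0$ such that $\phi_0=\eta(q+C_0)\geq0$. The function $(1-\eta)(q+C_0)$ is smooth, with logarithmic growth and bounded derivatives. Hence, for some $C_1>0$,
\[
\hl\phi_0+V-\pi c\,\delta_0=V_+-\hl\big[(1-\eta)(q+C_0)\big]\geq V_+-C_1.
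\]
Since $\hl\eta(0)>0$, there are $t,\varepsilon>0$ such that $t\hl\eta\geq C_1$ on $[-\varepsilon,\varepsilon]$. Take $\rho$ so large that $V\geq C_1+t\|\hl\eta\|_\infty$ for $|E|\geq\varepsilon\rho$. Then $\bar\phi=\phi_0+t\rho\,\eta(\cdot/\rho)$ is non-negative, has compact support, and satisfies
\begin{equation}\label{eq:barrier}
\hl\bar\phi+V-\pi c\,\delta_0\geq0.
\end{equation}

\emph{Step 2: minimization.} Fix $R$ with $\supp\bar\phi\subset(-R,R)$. On the set $\{\psi\in L^2(-R,R):0\leq\psi\leq V_+\}$, minimize
\[
\frac12\int\psi\,\Gamma_R\psi+\int\psi\,\Gamma_R(\pi c\,\delta_0-V).
\]
The set is convex and weakly compact, and the functional is continuous and strictly convex. So there is a unique minimizer $\psi$. By uniqueness it is even. The gradient of the functional at $\psi$ is
\[
\phi=\Gamma_R(\psi-V+\pi c\,\delta_0).
\]
This function is even, has the stated continuity, and solves the equation in \eqref{eq:obs} on $(-R,R)$. Minimality gives $\psi=0$ a.e. on $\{\phi>0\}$ and $\psi=V_+$ a.e. on $\{\phi<0\}$.

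\emph{Step 3: comparison.} On $\{\phi<0\}$ we have $\hl\phi=V_-\geq0$. Hence $\phi\geq0$ by Lemma~\ref{lem:mp}.

The function $\bar\phi-\phi$ is continuous, since the singularities at $0$ cancel. Where it is negative we have $\phi>0$ and $\psi=0$, so $\hl(\bar\phi-\phi)\geq0$ by \eqref{eq:barrier}. Hence $\phi\leq\bar\phi$.

Finally, for $E\notin\supp\bar\phi$,
\[
\hl\phi(E)=-\frac1\pi\int\frac{\phi(s)}{(E-s)^2}\,ds\geq\hl\bar\phi(E)\geq-V(E).
\]
Setting $\psi=\hl\phi+V$ outside $(-R,R)$ completes the construction.
\end{proof}

\begin{proposition}[sum rule]\label{prop:sum}
For every admissible $u\in\mathcal P$,
\begin{equation}\label{eq:sum}
\pi^2\F_c(u)=-\int\phi\,dE+\int\psi\,\gamma_u\,dE+\pi\int\phi\,dN_u+\mathcal R(u),
\end{equation}
where $\mathcal R(u)=0$ if $c=0$, and $\mathcal R(u)=\pi c\,(|\langle u\rangle|-\langle u\rangle)$ if $c>0$.
\end{proposition}

\begin{proof}
By Lemma~\ref{lem:F} and \eqref{eq:mean}, $\pi^2\F_c(u)=\int V\gamma_u-\pi c\gamma_u(0)+\mathcal R(u)$. Substitute $V-\pi c\,\delta_0=\psi-\hl\phi$ and apply \eqref{eq:dual} to $\phi$. This is allowed because $\phi\in L^4$ has compact support and $\hl\phi$ is a finite measure, being $O(E^{-2})$ at infinity.
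\end{proof}

The last three terms in \eqref{eq:sum} are non-negative. To find a field for which they vanish, we need to know the shape of $G$.

\subsection{Counting the Gaps}

Consider the measure $\varrho=\frac1\pi\psi\,dE+c\,\delta_0$ and the open set $\Omega=\R\setminus\supp\varrho$. The support of $\varrho$ is infinite, because $\psi\sim\log|E|$ at infinity.

\begin{lemma}\label{lem:count}
The function $\phi$ has at most two local maxima in $\Omega$, strict or not.
\end{lemma}

\begin{proof}
For $\im z>0$, define
\[
h(z)=i\int\log\frac{2(z-s)}i\,d\nu(s)-\frac i\pi\int\frac{\phi(s)}{(z-s)^2}\,ds,
\]
with the principal branch of the logarithm. The imaginary part of $h$ is the Poisson integral of $V+\hl\phi=\pi\varrho$. Its real part has distributional boundary values $\frac\pi2g'+\phi'$, since $g'=\operatorname{sign}*\,\nu$. Consequently $h$ extends analytically across $\Omega$ and is real there. On $\Omega$ we have
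\begin{equation}\label{eq:h}
\phi'=h-\frac\pi2g',\qquad\frac{h(E)-h(E')}{E-E'}=\int\frac{d\varrho(s)}{(s-E)(s-E')}.
\end{equation}

If $T=0$, then $\phi''=h'>0$ on $\Omega\setminus\{\pm\mu\}$. A local maximum can only occur at $\pm\mu$, and we are done.

Let $T>0$, so that $\phi$ is smooth on $\Omega$. Suppose that $E_1,E_2,E_3\in\Omega$ are distinct local maxima. For a smooth function $f$, let $L_f$ be the $3\times3$ Loewner matrix with entries
\[
(L_f)_{jl}=\frac{f(E_j)-f(E_l)}{E_j-E_l}\quad(j\neq l),\qquad(L_f)_{jj}=f'(E_j).
\]
By \eqref{eq:h}, $L_h$ is the Gram matrix in $L^2(\varrho)$ of the functions $(s-E_j)^{-1}$. These are linearly independent, so $L_h$ is positive definite. Moreover $\phi'(E_j)=0$ and $\phi''(E_j)\leq0$, so that
\begin{equation}\label{eq:loewner}
\frac\pi2L_{g'}=L_h+\operatorname{diag}\big(-\phi''(E_j)\big)
\end{equation}
is positive definite as well.

Now let
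\[
B_{jl}=\frac{(E_j-E_l)/2T}{\sinh\big((E_j-E_l)/2T\big)},\qquad B_{jj}=1.
\]
The function $x/\sinh x$ has a positive Fourier transform, so $B$ is positive definite. By the Schur product theorem, the entrywise product $L_{g'}\circ B$ is positive definite.

On the other hand, $g'(E)=\frac12\sum_\pm\tanh\frac{E\pm\mu}{2T}$. The identity $\tanh x-\tanh y=\sinh(x-y)\sech x\sech y$ gives
\[
(L_{g'}\circ B)_{jl}=\frac1{4T}\sum_\pm\sech\frac{E_j\pm\mu}{2T}\,\sech\frac{E_l\pm\mu}{2T}.
\]
This matrix has rank at most two, which is a contradiction.
\end{proof}

Let $G^*$ be the interior of the closure of $G$.

\begin{proposition}\label{prop:G}
\begin{itemize}
\item[(i)] If $c=0$, then $G^*$ is empty, or $(-b,b)$, or $(-b,-a)\cup(a,b)$ with $0<a<b$.
\item[(ii)] If $c>0$, then $G^*$ is $(-b,b)$, or $(-b,-a)\cup(-m,m)\cup(a,b)$ with $0<m<a<b$.
\item[(iii)] The set $G^*\setminus G$ is finite and $\psi=0$ a.e. on $G^*$. Every open interval on which $\psi=0$ a.e. is contained in $G^*$.
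\end{itemize}
\end{proposition}

\begin{proof}
The set $G$ is open, bounded and symmetric. Consider a component of $G$, other than the one containing $0$ if $c>0$. It lies in $\Omega$ and contains a local maximum of $\phi$. By Lemma~\ref{lem:count} there are at most two such components. Components which do not contain $0$ come in symmetric pairs. This gives (i), (ii) and the first sentence of (iii).

Suppose that $\psi=0$ a.e. on an open interval which is not contained in $G^*$. It has an open subinterval $J$ disjoint from $G$. Then $J\subset\Omega$ and $\phi=0$ on $J$. Every point of $J$ is a local maximum of $\phi$, contradicting Lemma~\ref{lem:count}.
\end{proof}

\section{Variational Characterizations}\label{sec:var}

We first characterize the minimizers by their spectrum.

\begin{proposition}\label{prop:min}
Every admissible $u\in\mathcal P$ satisfies
\[
\F_c(u)\geq-\frac1{\pi^2}\int\phi\,dE.
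\]
Equality holds if and only if $\mathcal G(u)=G^*$ and, when $c>0$, $\langle u\rangle\geq0$.
\end{proposition}

\begin{proof}
The inequality follows from \eqref{eq:sum}. Equality holds if and only if
\[
\int\psi\,\gamma_u\,dE=0,\qquad\int\phi\,dN_u=0,\qquad\mathcal R(u)=0.
\]
By (F3) and Proposition~\ref{prop:G}(iii), the first condition is equivalent to $\mathcal G(u)\subset G^*$. By (F4), the second is equivalent to $G\subset\mathcal G(u)$. This in turn is equivalent to $G^*\subset\mathcal G(u)$, because $G^*\setminus G$ is finite and $\sigma(H_u)$ has no isolated point. The third condition is the sign condition on $\langle u\rangle$.
\end{proof}

\subsection{The Massless Case}

\begin{proof}[Proof of Theorem~\ref{thm:1}]
Let $c=0$. By Proposition~\ref{prop:G}(i), $G^*$ is one of the sets in Lemma~\ref{lem:class}(a)--(c). Hence there is a field with $\mathcal G(u)=G^*$. It is unique up to translation and change of phase, and it is $0$, $b$ or $u_{a,b}$ respectively. By Proposition~\ref{prop:min}, these fields are exactly the minimizers.
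\end{proof}

\subsection{The Massive Case}

\begin{proof}[Proof of Theorem~\ref{thm:3}]
Let $c>0$ and use Proposition~\ref{prop:G}(ii). If $G^*=(-b,b)$, Lemma~\ref{lem:class}(b) shows that $u=b$ is the only real field with $\mathcal G(u)=G^*$ and $\langle u\rangle\geq0$. Otherwise, Lemma~\ref{lem:class}(d) gives exactly one such field up to translation, a kink--antikink crystal. Proposition~\ref{prop:min} concludes the proof.
\end{proof}

\section{The Phase Diagram}\label{sec:phase}

In this section $c=0$, and we prove Theorem~\ref{thm:2}.

\subsection{The Phase Boundaries}

If $V\geq0$, then $\F\geq0=\F(0)$ by Lemma~\ref{lem:F}, so the minimizer is $0$. Conversely, if the minimizer is $0$, then $G^*=\emptyset$. Thus $\phi=0$ and $V=\psi\geq0$. This proves (i).

For (ii), note that the minimizer is a non-zero constant if and only if $0\in G^*$. Fix $b>0$ and let
\[
f=\phi-\Gamma_b(\psi-V).
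\]
This function satisfies $\hl f=0$ in $(-b,b)$, and $f=\phi\geq0$ outside. By Lemma~\ref{lem:mp}, $f\geq0$. If $G\subset(-b,b)$, the lemma applies to $-f$ as well, and $f=0$. Since $\Gamma_b(0,E)=\frac1\pi\arcosh(b/|E|)$, we obtain
\begin{equation}\label{eq:kink}
\phi(0)\geq\int\Gamma_b(0,E)\psi(E)\,dE-\frac2\pi\mathcal K(b),
\end{equation}
with equality if $G\subset(-b,b)$.

Suppose $\mathcal K(b)\leq0$. By \eqref{eq:kink}, either $\phi(0)>0$, or $\psi=0$ a.e. on $(-b,b)$. In both cases $0\in G^*$, by Proposition~\ref{prop:G}(iii). Conversely, if $G^*=(-b,b)$, equality in \eqref{eq:kink} gives $\mathcal K(b)=-\frac\pi2\phi(0)\leq0$. This proves (ii), and (iii) follows from Theorem~\ref{thm:1}.

\subsection{Zero and Low Temperature}

For $T=0$, the function $V$ is $V^0(E)=\frac12\log(4|E^2-\mu^2|)$. It takes negative values, so (i) does not occur. Using $\arcosh(b/E)=\int_E^b(s^2-E^2)^{-1/2}ds$, we write
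\[
\frac2\pi\mathcal K(b)=\int_0^b\omega(s)\,ds,\qquad\omega(s)=\frac1\pi\int_{-s}^s\frac{V^0(E)}{\sqrt{s^2-E^2}}\,dE.
\]
The logarithmic potential of the arcsine law gives
\[
\omega(s)=\log\big(\mu+\sqrt{\mu^2-s^2}\big)\quad(s\leq\mu),\qquad\omega(s)=\log s\quad(s\geq\mu).
\]
The function $\omega$ decreases on $(0,\mu)$. So if $\mathcal K(b)\leq0$ for some $b<\mu$, then also $\mathcal K(\mu)\leq0$, and it suffices to consider $b\geq\mu$. Since $\int_0^1\log(1+\sqrt{1-t^2})\,dt=\frac\pi2-1$, we find
\[
\frac2\pi\mathcal K(b)=b\log b-b+\frac\pi2\mu\qquad(b\geq\mu).
\]
The minimum of $b\log b-b$ is $-1$, attained at $b=1$. Hence (ii) holds exactly when $\mu\leq2/\pi$.

Finally, fix $\mu>2/\pi$ and let $T\to0$. We have
\[
V(E)-V^0(E)=\frac12\sum_\pm w\Big(\frac{E\pm\mu}T\Big),\qquad w=\log|\cdot|*\tfrac14\sech^2\Big(\frac\cdot2\Big)-\log|\cdot|.
\]
The function $w$ belongs to $L^2(\R)$ and tends to $0$ at infinity. Therefore $V-V^0\to0$ in $L^2(\R)$ and uniformly on $[0,\mu/2]$. In particular $V$ takes negative values for small $T$. Moreover,
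\[
\frac{\mathcal K(b)}b=\int_0^1V(bt)\arcosh\frac1t\,dt
\]
converges to its value at $T=0$, uniformly in $b>0$. For $b\leq\mu/2$ this follows from the uniform convergence, and for $b\geq\mu/2$ from the Cauchy--Schwarz inequality.

The limit function is continuous and positive on $(0,\infty)$. It tends to $\frac\pi2\log2\mu>0$ as $b\to0$ and to $+\infty$ as $b\to\infty$, so it has a positive infimum. Thus neither (i) nor (ii) holds for small $T$, and the minimizer is a kink crystal. This completes the proof of Theorem~\ref{thm:2}.\qed

\end{document}
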